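\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\dive}{div}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]\newtheorem{defi}{Definition}[section]

\begin{document}
\title[Transition to chaos around Couette flow]{Closed Echo Loops and Subcritical Transition to Chaos for the 2D MHD Equations Around Couette Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
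We consider the 2D magnetohydrodynamic equations with equal viscosity and resistivity $\nu$ around Couette flow and a constant horizontal magnetic field, in a shearing box. This equilibrium is asymptotically stable for every $\nu>0$. For every fixed, sufficiently weak field and all small $\nu$, we construct a compact invariant set of perturbations of size $\nu^{1/6}$ on which the dynamics factors onto the full shift. These solutions are chaotic, never return to the laminar state, and dissipate about $\nu^{-1/3}$ times more energy than Couette flow. No force is applied, and the proof is not computer-assisted.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Stability thresholds of shear flows are studied in order to understand subcritical transition: a flow that is stable at every Reynolds number can still sustain irregular motion. This article proves that such motion exists around Couette flow for the two-dimensional magnetohydrodynamic equations
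\begin{equation}\tag{MHD}\label{MHD}
\begin{split}
\p_tV+(V\cdot\nabla)V+\nabla\Pi&=\nu\Delta V+(B\cdot\nabla)B,\\
\p_tB+(V\cdot\nabla)B&=\nu\Delta B+(B\cdot\nabla)V,\qquad \dive V=\dive B=0 .
\end{split}
\end{equation}
We write $V=ye_1+v$, $B=\alpha e_1+b$ and $U=(v,b)$.

Knobel \cite{K} showed on $\T\times\R$ that dissipation suppresses nonlinear echoes for Sobolev perturbations of size $\nu^{1/3}|\ln\nu|^{-1-r}$, $r>0$. Their $x$-dependent part then decays at the rate $\nu^{1/3}$. Results of this kind leave open whether echoes can ever overcome dissipation permanently. For the 2D Navier--Stokes equations they cannot, since the enstrophy of the perturbation is only dissipated. We show that in a magnetic field they can.

We work in the shearing box, where self-sustained turbulence has been observed numerically for this flow \cite{MGCH}. For $T>0$ we consider perturbations
\begin{equation}\label{box}
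U(t,x,y)=\sum_{(k,j)\in\Z^2\setminus0}\hat U(t,k,j)\,e^{i(kx+(jT-kt)y)},
\end{equation}
with $v$ odd and $b$ even under $(x,y)\mapsto(-x,-y)$. This class is invariant, and its solutions are global and smooth for $t>0$. At the times $t\in T\Z$ they are $2\pi/T$-periodic in $y$. Let $\cP$ be the time-$T$ map. Its fixed point $U=0$ is asymptotically stable for all $\nu,T>0$ and $\alpha\neq0$, see Remark \ref{rem:stable}. All $L^2$ norms are root mean squares over a period cell.

\begin{theorem}[Subcritical chaos]\label{thm:chaos}
There is $\alpha_0>0$ such that for every $0<|\alpha|\le\alpha_0$ there are $\nu_0,C>0$ with the following property. Let $N=10001$. For every $0<\nu\le\nu_0$ there exist $T\in[C^{-1}\nu^{-1/3},C\nu^{-1/3}]$ and a compact set $\Sigma\subset L^2$ of smooth perturbations with $\cP^N\Sigma=\Sigma$ such that:
\begin{itemize}
\item \textbf{Chaos.} There is a continuous surjection $\pi:\Sigma\to\{-1,1\}^{\mathbb N_0}$ with $\pi\circ\cP^N=\mathrm{shift}\circ\pi$. In particular, the topological entropy per unit time is at least $C^{-1}\nu^{1/3}$.
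\item \textbf{No relaminarization.} Every solution starting in $\Sigma$ satisfies
\begin{equation}\label{size}
C^{-1}\nu^{\frac16}\le\|U(t)\|_{L^2}\le\|U(t)\|_{L^\infty}\le C\nu^{\frac16}\qquad\text{for all }t\ge0 .
\end{equation}
\item \textbf{Non-laminar dissipation.} For every such solution and all $n\in\mathbb N_0$,
\begin{equation}\label{diss}
C^{-1}\nu^{\frac23}\le\frac1T\int_{nT}^{(n+1)T}\nu\|\nabla U\|_{L^2}^2\,dt\le C\nu^{\frac23}.
\end{equation}
\end{itemize}
\end{theorem}

Couette flow dissipates energy at the rate $\nu$. By the energy identity, \eqref{diss} also says that the long-time mean of the stress $b_1b_2-v_1v_2$ exceeds the laminar stress by a factor of order $\nu^{-1/3}$.

\begin{remark}
Rescaling lengths by $L$ changes $(\alpha,\nu)$ to $(L\alpha,L^2\nu)$. Hence Theorem \ref{thm:chaos} holds for every nonzero horizontal field if the box is long enough.
\end{remark}

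\begin{remark}
The solutions are periodic in $y$ and oscillate on the scale $\nu^{1/3}$. They do not have finite energy on $\T\times\R$ and are not small in high Sobolev norms, so the theorem does not determine the Sobolev threshold. We also do not claim that $\Sigma$ is attracting.
\end{remark}

\subsection{Approach and Main Result}
The proof has three steps.

\medskip\noindent\textbf{Step 1: Linear dynamics.} We take the magnetic flux function as vertical coordinate. On the time scale $T$, each Fourier mode is then a free Alfv\'en wave, except for one instantaneous amplification at its critical time.

\medskip\noindent\textbf{Step 2: Limit system.} At amplitude $\nu^{1/6}$ only the interaction of waves with $x$-averages survives the limit $\nu\to0$. In the limit system, two consecutive amplified waves produce an echo, which becomes the next amplified wave.

\medskip\noindent\textbf{Step 3: Uniform estimates.} The vorticity has size $\nu^{-1/6}$, so direct energy estimates fail on the time scale $T$. We use a normal form at low horizontal frequencies and the adiabatic invariance of the wave action at high ones.

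\medskip
The outcome is a scalar recurrence. The amplitude $\xi(U)\in\R$, the large number $\Theta$, the intervals $\cI_n$ and the compact set $\cS$ are defined in Sections \ref{sec:limit} and \ref{sec:main}. Each $U\in\cS$ comes with a previous amplitude $\xi_{-1}$.

\begin{theorem}[The echo loop]\label{thm:main}
Let $0<\alpha\le\alpha_0$, $\nu\le\nu_0(\alpha)$, $U\in\cS$ and $\xi_j=\xi(\cP^jU)$. Suppose that $0\le n<N$ and $|\xi_j|\in\cI_j$ for $0\le j\le n$. Then $\xi_{n+1}$ is defined and
\begin{equation}\label{rec}
\xi_{n+1}=\Theta\,\xi_{n-1}\,\xi_n^2\,(\xi_n^2-1+e_n),\qquad |e_n|\le N^{-3}.
\end{equation}
If $|\xi_j|\in\cI_j$ for all $0\le j\le N$, then $\cP^NU\in\cS$, and \eqref{size}, \eqref{diss} hold on $[0,NT]$.
\end{theorem}

\subsection{Literature Overview}
For the 2D Navier--Stokes equations, Sobolev stability at size $\nu^{1/3}$ is proved in \cite{MZ,WZ}. For MHD we refer to \cite{D,K}, and to \cite{WYZ} for the exponent $1/3$ in an infinite channel. Echo chains explain the Gevrey regularity in \cite{BM} and cause norm inflation \cite{DM,KZ}. They move towards lower horizontal frequencies and terminate.

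The idea that transient growth and nonlinear feedback can sustain each other goes back at least to \cite{TTRD}. For \eqref{MHD} this was found numerically in \cite{MGCH}, where the feedback is called the nonlinear transverse cascade. Chaotic sets on the boundary of the laminar basin of shear flows have been computed, for example in \cite{SYE}. Two recent rigorous results are computer-assisted: steady states near 3D Couette flow \cite{BGIY}, and a homoclinic tangle for the 2D Navier--Stokes equations \cite{NSC}. We know of no earlier proof of chaos around a stable Couette flow.

Several of our tools are borrowed. The flux coordinate is the magnetic version of the von Mises transformation, compare \cite{LXY}. The weighted unknowns follow the symmetrization in \cite{D,K}. The normal form is the Lagrangian linearization of the Chaplygin gas, see \cite{Br}. The high-frequency energy comes from a superadiabatic iteration \cite{Ne}, and the symbolic dynamics from stretching along paths \cite{KY}.

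\subsection{Structure of the Article}
Section \ref{sec:heur} explains the mechanism. Section \ref{sec:unk} introduces the unknowns, and Section \ref{sec:limit} analyzes the limit system. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and Theorem \ref{thm:chaos} in Section \ref{sec:horse}. The appendix contains the linear estimates.

\subsection{Notations and Conventions}
By the symmetry $B\mapsto-B$ we assume $\alpha>0$. The mode $(k,j)$ has wave vector $K=(k,m)$ with $m=jT-kt$, and $\Lambda$ is the multiplier $|K|$. Hats are omitted. We write $F_=$ for the $x$-average, $F_{\neq}=F-F_=$, $[F]$ for the mean over a cell, and $\langle a\rangle=(1+a^2)^{1/2}$. We set $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Functions with jumps in time are right-continuous.

\section{Nonlinear Heuristics}\label{sec:heur}
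This section is not used in the proofs. The mode $(1,n)$ is critical at time $nT$, when its vertical frequency vanishes. It then gains a factor $G\approx\pi/\alpha$ and continues as an Alfv\'en wave, of size $\eps X_n$ say. If $\nu T^3\approx1$, the remains of the wave $(1,n-1)$ are still present. The two waves create an $x$-average of size $\eps^2X_nX_{n-1}$ in the mode $(0,1)$. This average scatters $(1,n)$ into $(1,n+1)$, which has not yet been amplified. Thus
\[
X_{n+1}\approx \alpha\eps^2T\,G\,X_n^2X_{n-1},
\]
and the loop closes for $\eps\approx T^{-1/2}\approx\nu^{1/6}$.

The new wave also acts back on the average, which adds a quintic term. The relative size of the two terms depends on the Alfv\'en phase $\alpha T$ modulo $2\pi$. We choose this phase so that they cancel at a certain amplitude, which gives the factor $\xi_n^2-1$ in \eqref{rec}. Near $|\xi_n|=1$, a tiny change of $\xi_n$ reverses the sign of $\xi_{n+1}$. Our solutions make one such choice every $N$ periods. In between they stay near the small amplitude $\Theta^{-1/2}$, where all harmonics $|k|\ge2$ are damped.

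\section{Construction of Adapted Unknowns}\label{sec:unk}
\subsection{Flux Coordinates}
Write $v=(\psi_y,-\psi_x)$, $\omega=\Delta\psi$ and $B=\alpha(Y_y,-Y_x)$, where $Y-y$ is odd and of the form \eqref{box}. With $J=\alpha\Delta Y$,
\[
(\p_t+V\cdot\nabla-\nu\Delta)Y=0,\qquad(\p_t+V\cdot\nabla-\nu\Delta)\omega=B\cdot\nabla J .
\]
As long as $|b|\le\alpha/2$ we can write $y=Y+h(t,x,Y)$. In the coordinates $(t,x,Y)$, the operators $\p_t+V\cdot\nabla-\nu\Delta$, $B\cdot\nabla$ and $\Delta$ become
\[
\p_t+(Y+h+v_1)\p_x-\nu\mathcal D,\qquad\frac{\alpha\,\p_x}{1+h_Y},\qquad\frac{\dive\mathbb A\nabla}{1+h_Y},
\]
where
\[
\mathbb A=\begin{pmatrix}1+h_Y&-h_x\\-h_x&\frac{1+h_x^2}{1+h_Y}\end{pmatrix},\qquad\mathcal D=\frac{\mathbb A:\nabla^2}{1+h_Y}.
\]
From now on Fourier series refer to $(x,Y)$. A dot denotes $\p_t+Y\p_x$, which is the time derivative of the Fourier coefficients.

Let $W=(1+h_Y)\omega=\dive\mathbb A\nabla\psi$. Applying the first operator to $y$ gives the equation for $h$ below. Its $Y$-derivative and the identity $(1+h_Y)\mathcal D\omega=\dive\mathbb A\nabla\omega+\omega_Y\mathcal Dh$ give the equation for $W$:
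\begin{equation}\label{hW}
\begin{split}
\dot h&=-\p_x(\psi+\tfrac12h^2)+\nu\mathcal Dh,\\
\dot W&=\p_x\big(\alpha J-(v_1+h)W\big)+\nu\dive\mathbb A\nabla\omega+\nu\p_Y(\omega\,\mathcal Dh).
\end{split}
\end{equation}
The inviscid terms are $\p_x\,\delta H/\delta W$ and $\p_x\,\delta H/\delta h$ for
\[
H=\frac12\Big[\mathbb A\nabla\psi\cdot\nabla\psi+\alpha^2\frac{1+h_x^2}{1+h_Y}-h^2W\Big].
\]
We set $p=(\Lambda h,\alpha^{-1}\Lambda^{-1}W)$ and $\lambda=-km/|K|^2$. Then $H=\alpha^2(\frac12+\frac12\|p\|_{L^2}^2+\mathcal H(p))$ and
\begin{equation}\label{p}
\dot p=i\alpha k\,\sigma_1\big(p+\nabla\mathcal H(p)\big)+\lambda\sigma_3p-\nu\Lambda^2p+\nu\mathcal Q(p).
\end{equation}
Solving for $\nabla\psi$ by a Neumann series and using $[h^2W]=-2[h\nabla h\cdot\nabla\Delta^{-1}W]$, we find the following structure.
\begin{itemize}
\item[(A1)] $\mathcal H$ is a series of real forms of degree $n\ge3$. Each is a sum of at most $C^n$ expressions built from products and the multipliers $ik/|K|$, $im/|K|$, $1/|K|$.
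\item[(A2)] $\mathcal Q$ is a series of terms of degree $n\ge2$, built in the same way with two more derivatives. Their symbols are bounded by $C^n(|K_1|+\dots+|K_n|)^2$.
\end{itemize}

\subsection{Linear Dynamics}
For $k\ne0$ let $\tau=t-jT/k$, so that $\langle\tau\rangle^{-1}=|k|/|K|$ and $\lambda=\tau/(1+\tau^2)$. Every solution of
\begin{equation}\label{lin}
\dot p=i\alpha k\sigma_1p+\lambda\sigma_3p
\end{equation}
is asymptotic, as $\tau\to\pm\infty$, to a solution $p^\pm$ of $\dot p=i\alpha k\sigma_1p$. Define the matrix $\Omega(\tau)$ by $\Omega p(\tau)=p^-(\tau)$ for $\tau<0$ and $\Omega p(\tau)=p^+(\tau)$ for $\tau\ge0$. For $k=0$ let $\Omega=1$. The adapted unknowns are the real functions
\[
(\rho,w)=i\sgn(m)\,\sigma_3\,\Omega p .
\]
Here $\rho$ is even and $w$ is odd. Their coefficients are therefore real and imaginary, respectively, and $\rho+w$ determines both. For $k\ge1$, the coefficient $Z$ of $i(\rho+w)$ jumps at $\tau=0$ by a real-linear map $S_k$.

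\begin{lemma}\label{lem:lin}
We have $\Omega^{\pm1}=1+O_\alpha(|k|/|K|)$. With absolute constants and a number $G=(\pi+o(1))/\alpha$ as $\alpha\to0$,
\[
S_1Z=G\im Z+O(|Z|),\qquad\|S_k\|\le\min\big(CG,\,1+C(\alpha k)^{-2}\big).
\]
\end{lemma}
The proof is given in the appendix.

\begin{remark}\label{rem:stable}
The bound on $\Omega$ holds for every $\alpha>0$, so the propagator of \eqref{lin} is uniformly bounded. The linearization of \eqref{p} thus decays like $e^{-\nu t^3/12}+e^{-\nu T^2t}$ in $L^2$. Hence $D\cP(0)$ has spectral radius less than one, and $0$ is asymptotically stable.
\end{remark}

\subsection{The Hydrostatic System}
In the nonlinear terms, replace $k/|K|$ and $1/|K|$ by $0$, $m/|K|$ by $\sgn m$, and $\Omega$ by $1$. Also drop the $x$-derivatives in the viscous terms. This amounts to $h_Y=\rho$, $W=\alpha w_Y$ and $\psi_Y=\alpha(1+\rho)w$; the constants of integration vanish by parity. Then \eqref{hW} becomes
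\begin{equation}\label{hyd}
\begin{split}
\dot\rho+\alpha\p_x\big((1+\rho)w\big)&=\nu\p_Y\big((1+\rho)^{-2}\rho_Y\big),\\
\dot w+\tfrac\alpha2\p_x\big(w^2-(1+\rho)^{-2}\big)&=\nu(1+\rho)^{-2}w_{YY}.
\end{split}
\end{equation}
For $\nu=0$, the function $R=w+1-(1+\rho)^{-1}$ is transported with speed $\alpha(w+(1+\rho)^{-1})$. Along the same characteristics, $\chi=x+\p_x^{-1}\rho_{\neq}/(1+\rho_=)$ has the $x$-independent derivative
\[
\alpha\,\mathcal C,\qquad\mathcal C=\frac{1+((1+\rho)w)_=}{1+\rho_=}.
\]
It follows that
\begin{equation}\label{nf}
\mathcal N=\sum_{k\neq0}\frac{e^{ikx}}{2\pi}\int_\T R\,e^{-ik\chi}\chi_x\,dx\quad\text{satisfies}\quad\dot{\mathcal N}+\alpha\,\mathcal C\,\p_x\mathcal N=0 .
\end{equation}
We use \eqref{nf} only as an identity between Taylor polynomials of degree three in $(\rho,w)$.

\subsection{Slow Variables}
Define $\delta=e^{-\beta}$ by
\[
G=\delta^{-16/15},
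\]
so that $\beta\to\infty$ as $\alpha\to0$. Lemma \ref{lem:resp} provides a phase $\varphi=\varphi(\beta)$. Let $T$ be an element of $\alpha^{-1}(\varphi+2\pi\Z)$ nearest to $(\beta/\nu)^{1/3}$. Then $\beta_T:=\nu T^3\to\beta$ as $\nu\to0$. With $s=t/T$, $z=TY$ and $\eps=(2/(\alpha T))^{1/2}$, we write
\[
(\rho+w)_{\neq}=2\re\sum_{k\ge1}(-i\eps)e^{ik(x-\alpha t)}f^k(s,z),\qquad\zeta=\alpha T(w_=-\rho_=),
\]
where $f^k=\sum_jf^k_j(s)e^{i(j-ks)z}$. The real function $\zeta$ has mean zero, is continuous in time, and determines $w_=$ and $\rho_=$ by parity.

\section{The Limit System}\label{sec:limit}
Section \ref{sec:main} shows that, as $\nu\to0$, the waves are governed by
\begin{equation}\label{wave}
\begin{gathered}
\p_sf^k_j=-\beta(j-ks)^2f^k_j-ik\sum_lc_lf^k_{j-l},\\
f^k_j\mapsto e^{ij\varphi}S_k(e^{-ij\varphi}f^k_j)\quad\text{at }s=j/k .
\end{gathered}
\end{equation}
Let $f=f^1$, $I=|f|^2$ and $\check I(z)=I(-z)$. The real potential $c$ is given by
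\begin{equation}\label{zonal}
c=\zeta+I-\check I,\qquad\p_sc_j=-\beta j^2(c_j+2\overline{I_j})\quad\text{for }s\notin\Z,
\end{equation}
with $\zeta$ continuous. Note that $c_0=0$. The \emph{limit system} consists of \eqref{zonal} and \eqref{wave} for $k=1$. Restarting the clock at $s=1$ gives the new data
\begin{equation}\label{restart}
f^{new}_0=S_1\big(e^{-i\varphi}f_1(1^-)\big),\qquad f_j^{new}=e^{-i\varphi}f_{j+1}(1^-)\ \ (j\ne0),\qquad\zeta^{new}=\zeta(1).
\end{equation}
In this section constants are absolute, $o(1)$ refers to $\beta\to\infty$, and $A\preceq A'$ means $A\le\beta^CA'$. We put $a_*=\beta^{-10}$.

\subsection{The Echo Response}
The following system is the linearization around a single wave $f_0=P$. The unknowns $(l,r,q)$ stand for $(f_1,f_{-1},c_1)$.

\begin{lemma}\label{lem:resp}
There are $\varphi\in(\frac\pi6,\frac\pi3)$ and $\varkappa\in[C^{-1}\beta^{-1/2},2\beta]$ such that the following holds. Let $X\in[-2a_*,2a_*]$, $P=X\delta^{s^3/3}$ and
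\[
l'=-\beta(1-s)^2l-iPq,\qquad r'=-\beta(1+s)^2r-iP\bar q,\qquad q'=-\beta q-2\beta P(\bar l+r),
\]
with $(l,r,q)(0)=(0,e^{-i\varphi},2iX\sin\varphi)$. Then
\[
\im\big(e^{-i\varphi}l(1)\big)=\delta^{\frac13}\varkappa X^2\big(X^2-a_*^2+o(a_*^2)\big).
\]
\end{lemma}
\begin{proof}
Write $q=X\delta^s\gamma$ and $L(u)=\int_0^1\delta^{s^2}u\,ds$. Integrating the first two equations gives $l(1)=-i\delta^{1/3}X^2L(\gamma)$ and
\[
\gamma=\gamma_0-iX^2\mathcal K\bar\gamma,\qquad\gamma_0=2i\sin\varphi-e^{-i\varphi}\eta,
\]
where
\[
\eta(s)=2\beta\int_0^s\delta^{\tau^2+\frac23\tau^3}d\tau,\qquad\mathcal Ku(s)=4\beta\int_0^s\delta^{\frac23\tau^3}\int_0^\tau\sinh\big(\beta(\tau^2-\sigma^2)\big)u(\sigma)\,d\sigma\,d\tau .
\]
The norm $\sup\delta^{s^2}|u|$ dominates $|L(u)|$. In this norm $\|\mathcal K\|\le2\beta$ and $\|\gamma_0\|\lesssim\beta^{1/2}$. The kernel of $\mathcal K$ is real, and
\[
\re(e^{-i\varphi}\gamma_0)=1-(1+\eta)\cos2\varphi,\qquad\re(-ie^{-i\varphi}\bar\gamma_0)=-\sin2\varphi .
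\]
The Neumann series therefore yields
\[
\re\big(e^{-i\varphi}L(\gamma)\big)=L(1)-L(1+\eta)\cos2\varphi-\varkappa X^2+O(\beta^{\frac52}X^4),\qquad\varkappa:=L(\mathcal K1)\sin2\varphi .
\]
We have $L(1)\le\beta^{-1/2}$. Restricting the positive integrands to $s\approx\beta^{-1/2}$ gives $L(\eta)\gtrsim1$ and $L(\mathcal K1)\gtrsim\beta^{-1/2}$. By the intermediate value theorem, $L(1)-L(1+\eta)\cos2\varphi=\varkappa a_*^2$ for some $\varphi\in(\frac\pi6,\frac\pi3)$. Since $\beta^{5/2}a_*^2=o(\varkappa)$, the claim follows.
\end{proof}

\subsection{One Period}
Let $j_0\ge10$ be an integer, to be fixed later. No constant in this section depends on it. For $0\le s\le1$ define
\[
|f|_s=\sum_j\delta^{-\ell(s)\min(|j|,j_0)}|f_j|,\qquad\ell(s)=\tfrac13+s-s^2+\tfrac13s^3 .
\]
This is an algebra norm equivalent to the $\ell^1$ norm. We have $\ell(1)=\frac23$ and $\ell'=(1-s)^2$. Let $f^\circ$ be $f$ with the modes $0$ and $-1$ removed.

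\begin{defi}
For real $X,X_-$, the class $\mathcal B(X,X_-)$ consists of the data $(f,\zeta)$ with $\re f_0=X$ and
\begin{equation}\label{B}
|\im f_0|\le\delta^{\frac23},\qquad|f_{-1}-\delta^{\frac13}e^{-i\varphi}X_-|+|f_1|+|\zeta_1|\le\delta^{0.99},\qquad|f^\circ|_0+|\zeta|_0\le\delta^{\frac14}.
\end{equation}
\end{defi}

\begin{lemma}\label{lem:period}
Consider a solution of the limit system with data in $\mathcal B(X,X_-)$, where $|X|,|X_-|\le2a_*$.
\begin{itemize}
\item[(i)] For $0\le s<1$ we have $|f|_s+|c|_s+|\zeta|_s=o(1)$ and $f_0=\delta^{s^3/3}(X+O(\delta^{2/3}))$.
\item[(ii)] The data \eqref{restart} lie in $\mathcal B(X_+,X)$, with an extra factor $\frac12$ on the right of each bound in \eqref{B}, and
\[
X_+=G\delta^{\frac23}\varkappa X_-X^2\big(X^2-a_*^2+o(a_*^2)\big)+O(\delta^{\frac14}).
\]
\item[(iii)] Suppose that $|X|,|X_-|\le a:=\delta^{0.199}$ in this period and in the two preceding ones. Then
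\begin{equation}\label{calm}
|c_1(s)|\preceq a^2\delta^{\frac13+s}+a^4\delta^{\ell(s)},\qquad\sum_{2\le|j|\le j_0}\delta^{-\frac{|j|}3}\sup_{0\le s<1}|c_j|\preceq a^4 .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $F=|f(0)|_0\le|X|+|X_-|+2\delta^{1/4}$. Let $F_*$ and $C_*$ be the norms of $f$ and $c$ with the supremum in $s$ taken inside the sum. We have $(j-s)^2\ge|j|\ell'$ and $j^2\ge|j|\ell'$ for all $j$, and $j^2-|j|\ell'\ge j^2/2$ for $|j|\ge2$. Duhamel's formula gives
\[
F_*\le F+C_*F_*,\qquad C_*\le|\zeta(0)|_0+C\beta F_*^2 .
\]
By continuity, $F_*\le2F$ and $C_*=o(1)$. Since $c_0=0$, the source of $f_0$ is $O(\delta^{2\ell})$. As $2\ell\ge\frac23+\frac13s^3$, this proves (i).

(ii) In the equations for $f_1$, $f_{-1}$ and $c_1$, the products that do not contain $f_0$ are $O(\beta\delta^{3\ell})$ in total. Those that contain $f_0$ are $O(\beta\delta^{\ell+s^3/3})$. Since $(\ell+s^3/3)'\le1$,
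\[
|c_1(1^-)|+|I_1(1^-)|+|f_{-1}(1^-)|\lesssim\beta\delta .
\]
Also $|f_2(1^-)|\le\delta^{4/3}$, and Lemma \ref{lem:lin} gives $|\im f_0^{new}|\lesssim|f_1(1^-)|\lesssim F\delta^{2/3}$. With (i), these are the first two bounds in \eqref{B}. Under \eqref{restart}, the weight of every mode of $\zeta$ and of $(f^{new})^\circ$ drops by a factor $\delta^{1/3}$ or more. The only exception is $f^{new}_{-2}$, whose weighted size is $O(\beta\delta^{1/3})$ by the last display. This is the third bound.

Next compare $(f_1,f_{-1},c_1)$ with $\delta^{1/3}X_-(l,r,q)$ from Lemma \ref{lem:resp}. Since $c_1=\zeta_1+2i\im I_1$, the initial difference is $O(\delta^{0.99})$. Multiply the difference by $\delta^{-\ell(s)}$. The result solves a linear system with nonpositive diagonal, coupling $O(\beta a_*)$ and source $O(\beta\delta^{2/3})$. Hence
\[
f_1(1^-)=\delta^{\frac13}X_-l(1)+O(\delta^{\frac13+0.99}).
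\]
Since $G\delta^{1/3+0.99}\le\delta^{1/4}$, Lemmas \ref{lem:lin} and \ref{lem:resp} give the formula for $X_+$.

(iii) In all three periods $F\le3a$. After the first, $|\zeta|_0\lesssim\delta^{1/3+1/4}\le a^2$. From then on $C_*\preceq a^2$, so $f$ differs from its free viscous evolution by $\preceq a^3$ in the weighted norm. Over one period, the free evolution multiplies each mode $j\ne0,1$ by at most $\delta^{7/3}$. So at the start of the third period $|f^\circ|_0\preceq a^3$ and $|\zeta_1|\preceq a^2\delta^{2/3}$. The modes $|j|\ge2$ of $\zeta$ then have norm $\preceq a^2\delta^{2/3}\le a^4$.

Thus, up to an error $\preceq a^4$ in the norm defining $C_*$, the function $c$ has only the modes $\pm1$, with data $\preceq a^2\delta^{1/3}$. Their source is the product of the freely evolving modes $f_0$ and $f_{-1}$, which is $\preceq a^2\delta^{1/3+s}$. This proves \eqref{calm}.
\end{proof}

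\subsection{Amplitude Intervals}
Let $\Theta=G\delta^{2/3}\varkappa a_*^4=\delta^{-2/5+o(1)}$. Define $r_n>0$ by
\[
r_{n+1}=\Theta r_{n-1}r_n^2\quad(1\le n\le N-1),\qquad r_0=r_N=1 .
\]
This is a linear problem for $\ln r_n$, with characteristic roots $1\pm\sqrt2$. Up to an error of $10^{-5}$ for large $\beta$,
\[
\frac{\ln r_n}{\ln\delta}=\frac15\Big(1-(1+\sqrt2)^{n-N}-(1-\sqrt2)^n\Big).
\]
In particular,
\begin{equation}\label{rn}
\delta^{0.29}\le r_n\le\delta^{0.11}\ \ (0<n<N),\qquad r_n\ge\delta^{0.22}\ \ (n\ne1),\qquad r_n\le\delta^{0.1995}\ \ (7\le n\le N-7).
\end{equation}
We set
\[
\cI_n=[r_ne^{-\theta_n},r_ne^{\theta_n}],\qquad\theta_n=\tfrac12+n(N-n)N^{-2}.
\]
Start from data in $\mathcal B(a_*\xi_0,a_*\xi_{-1})$ with $|\xi_{-1}|\in\cI_{N-1}$, and call the successive amplitudes $a_*\xi_n$. Suppose that $|\xi_j|\in\cI_j$ for $j\le n$, where $n<N$. Then $\Theta|\xi_{n-1}|\xi_n^2\gtrsim\delta^{0.22}$ by \eqref{rn}, and Lemma \ref{lem:period} gives
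\begin{equation}\label{limrec}
\xi_{n+1}=\Theta\xi_{n-1}\xi_n^2\big(\xi_n^2-1+o(1)\big).
\end{equation}

\subsection{Damping of the Higher Harmonics}
\begin{lemma}\label{lem:harm}
Suppose that $|\xi_n|\in\cI_n$ for $0\le n<N$. Replace $c$ in \eqref{wave} by its truncation to $|j|\le j_0$. Then for every $k\ge2$ the propagator from $s=0$ to $s=N$ has $\ell^2$ norm at most $\frac18$.
\end{lemma}
\begin{proof}
\textbf{General periods.} Let $\mu=j-ks$. Use the $\ell^2$ norm with weight $\delta^{-\theta(s)\mu/5}$, where $0\le\theta\le1$ and $|\theta'|\le1$. Between jumps it grows at a rate of at most $\beta\sup_\mu(|\mu|/5-\mu^2)+k$. Each period has $k$ jumps, of norm at most $CG$. So the growth over one period is at most $\delta^{-2k}$. We raise $\theta$ from $0$ to $1$ in the first period and lower it to $0$ in the last.

\textbf{The periods $10\le n\le N-7$.} Here \eqref{calm} holds by \eqref{rn}. Restart the clock and consider the step $i/k<s\le(i+1)/k$, with $0\le i<k$. At its start, give the mode $j=i+l$ the weight $\delta^{-l/5}$ if $l\le0$ and $G\delta^{-l/5}$ if $l\ge1$. The final jump and the change $i\to i+1$ together multiply the norm by at most $C\delta^{1/5}$.

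Let $\mathsf U$ be the propagator of the step before the jump, and expand it in its Duhamel series. For the weight $\delta^{-l/5}$ alone it has norm at most $2$. It remains to bound the entries from $l\le0$ to $l+d\ge1$, which carry the extra factor $G$. By \eqref{calm},
\[
\sum_{d\ge2}\delta^{-\frac d3}\sup_l|\mathsf U_{l+d,l}|\preceq a^4,\qquad|\mathsf U_{1,0}|\preceq\int_0^1\big|c_1\big(\tfrac{i+\sigma}k\big)\big|\,\delta^{\frac{\sigma^3+(1-\sigma)^3}{3k}}d\sigma+a^4\delta .
\]
For the last term we used that two or more nonzero integers with sum $1$ have total modulus at least $3$. Now $\ell(s)-\frac4{15}\ge\min(s-\frac13,\frac15)$, as one sees by treating $s\le\frac25$ and $s\ge\frac25$ separately. Hence $G|c_1|\preceq\delta^{-0.004}(\delta^{s-1/3}+\delta^{1/5})$. Moreover $\sigma+\frac13(\sigma^3+(1-\sigma)^3)\ge\frac13$ and $Ga^4\delta^{2/3-1/5}=\delta^{1/5-0.004}$. The step therefore has norm
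\[
\preceq\delta^{\gamma_i-0.004},\qquad\gamma_i=\min\Big(\frac ik+\frac1{3k}-\frac13,\ \frac15\Big).
\]
The midpoint rule for convex functions gives, for $k\ge2$,
\[
\frac1k\sum_{i<k}\gamma_i=\frac15-\frac1k\sum_{i<k}\Big(\frac8{15}-\frac1{3k}-\frac ik\Big)_+\ge\frac15-\frac12\Big(\frac8{15}+\frac1{6k}\Big)^2>0.0098 .
\]
So each of these periods contracts by $\delta^{k/200}$. Switching between the two weights costs a factor $G$. The total norm is at most $G\delta^{-32k+(N-16)k/200}\le\frac18$.
\end{proof}

We now fix $\alpha$, and thus $\beta$. For any real $c$, the nonlinear term in \eqref{wave} is skew-adjoint, and $\int_0^1\operatorname{dist}(ks,\Z)^2ds=\frac1{12}$. So the propagator over $[0,N]$ has norm at most $\|S_k\|^{kN}e^{-\beta N/12}$. By Lemma \ref{lem:lin} there is $k_0$ such that this is at most $\frac18$ for $k\ge k_0$. For the same reason, the propagators over all subintervals are bounded uniformly in $k$ and $c$.

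For $k<k_0$ the propagator is consequently Lipschitz in $c\in L^1_sL^\infty_z$. The truncation changes $c$ by at most $\delta^{j_0/3}$. We fix $j_0$ so large that Lemma \ref{lem:harm} holds without truncation, with the bound $\frac14$.

\section{Proof of the Main Theorem}\label{sec:main}
In this section constants may depend on $\alpha$, and $o(1)$ refers to $\nu\to0$.

\subsection{Norms and Bootstrap Hypotheses}
Let $k_1=\lfloor T^{1/100}\rfloor$, $k_*=\lceil\frac54k_1\rceil$ and
\[
d(k)=\min\big(|k|,\max(2k_1-|k|,\tfrac34k_1)\big).
\]
The function $d$ is subadditive. Indeed, if $|l|\le\frac34k_1$, then $d(l)=|l|$ and $d$ is $1$-Lipschitz. If $|k|,|l|\ge\frac34k_1$, then $d(k)+d(l)\ge\max d$.

With $\mu=j-ks$, let $\cX$ be $\ell^2$ with the weight $\langle\mu\rangle^4\langle T^{-1/10}\mu\rangle^{1000}$. Let $\cX^\pm$ have the extra weight $\langle\mu\rangle^{\pm1}$, and put $\mathcal Y=L^\infty_s\cX\cap L_s^2\cX^+$. Uniformly in $T$, the norms of $\cX$ and $\cX^\pm$ dominate the $\ell^1$ norm and satisfy
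\begin{equation}\label{tame}
\|uu'\|\lesssim\|u\|_{\ell^1}\|u'\|+\|u\|\,\|u'\|_{\ell^1}.
\end{equation}
Let $D$ be the multiplier $k$ and $g=D^{-1/2}\mathbf 1_{k>k_1}p$. In Subsection \ref{sec:high} we construct a continuous function $E=(1+o(1))\|g\|^2_{L^2}$ of the state. Let $N_0$ be a large absolute constant and $N_1=20N_0+5$. The constant $M=M(\alpha)$ is fixed below.

\begin{defi}
For data with $|b|\le\alpha/2$ let $\xi(U)=a_*^{-1}\re f^1_0(0)$. The set $\cS$ consists of the data with $\|U\|_{L^\infty}\le\alpha/2$ such that
\begin{itemize}
\item[(S1)] $\|\nabla^{N_1}U\|_{L^2}\le\nu^{-2N_1}$;
\item[(S2)] $\|g\|_{L^2}\le2e^{-0.99k_1}$ and $E\le E_*:=e^{-1.98k_1}$;
\item[(S3)] $e^{d(k)}\|f^k\|_{\ell^2}\le T^{-1/3}$ and $e^{d(k)}\|f^k\|_{\cX}\le T^{-1/4}$ for $2\le k\le k_*$;
\item[(S4)] $\|f^1\|_\cX+\|\zeta\|_\cX\le M$;
\item[(S5)] $(f^1,\zeta)\in\mathcal B(a_*\xi_0,a_*\xi_{-1})$ for some $\xi_0,\xi_{-1}$ with $|\xi_0|\in\cI_0$ and $|\xi_{-1}|\in\cI_{N-1}$.
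\end{itemize}
\end{defi}
By (S1), $\cS$ is compact in $H^{N_1-1}$ and hence in $L^2$.

\medskip\noindent\textbf{Bootstrap hypotheses.} Let $U(0)\in\cS$ and let $M'\gg M$ be independent of $\nu$. On an interval $0\le s<s_*$ with $s_*\le N$ we assume
\begin{gather}
\|U\|_{L^\infty}\le\tfrac\alpha2,\qquad\|g\|_{L^2}\le3e^{-0.99k_1},\qquad\|\zeta\|_{\mathcal Y}+\sum_{1\le k\le k_*}e^{d(k)}\|f^k\|_{\mathcal Y}\le M',\label{H1}\\
\|f^1\|_{\ell^1}+\|\zeta\|_{\ell^1}\le1.\label{H2}
\end{gather}
Constants may depend on $M'$ unless stated otherwise.

The standard energy estimate in the original coordinates, with $\|U\|_{L^\infty}\le1$, reads
\[
\tfrac d{dt}\|\nabla^{N_1}U\|_{L^2}^2+\nu\|\nabla^{N_1+1}U\|_{L^2}^2\lesssim\nu^{-1}\|\nabla^{N_1}U\|_{L^2}^2 .
\]
By interpolation with $\|U\|_{L^2}\le1$, the norm decreases whenever it exceeds $(C/\nu)^{N_1}$. Thus (S1) persists, and changing coordinates gives $\|\Lambda^{20N_0}p\|_{L^2}\le T^C$. Interpolating with \eqref{H1},
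\begin{equation}\label{tail}
\big\|e^{0.9\min(|k|,k_1)}\Lambda^{N_0}p\big\|_{L^2}\le T^C .
\end{equation}
This weight is submultiplicative, while $d(k)=\frac34k_1$ for $|k|\ge k_*$. So in estimates with the weight $e^{d(k)}$, input, intermediate and output frequencies $|k|>k_*$ contribute $O(T^Ce^{-k_1/10})$ and can be ignored. In particular $\|U\|_{L^\infty}\lesssim\|p\|_{\ell^1}\lesssim\eps$, and the series in (A1) and (A2) converge.

\subsection{High Frequencies}\label{sec:high}
All norms in this subsection are $L^2$ norms. Expand \eqref{p} around $p^\flat=\mathbf 1_{|k|\le k_1}p$ and project on $k>k_1$. Since $p^\flat$ is $O(\eps)$ with the weight $e^{|k|}$, the terms containing only $p^\flat$ are $O(T^Ce^{-k_1})$. So are those linear in the modes $k<-k_1$. By \eqref{tail}, so are those quadratic in $p-p^\flat$. Hence
\begin{equation}\label{g}
\dot g=i\alpha\sigma_1D^{\frac12}(1+\mathsf H)D^{\frac12}g+\lambda\sigma_3g-\nu\Lambda^2g+\nu\mathsf Qg+O(T^Ce^{-k_1}).
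\end{equation}
Here $\mathsf H=\mathcal H''(p^\flat)$ and $\mathsf Q=D^{-1/2}\mathcal Q'(p^\flat)D^{1/2}$ are compressed to $k>k_1$, and $\mathsf H$ is self-adjoint.

For an operator with matrix $\mathsf B_{KK'}$ we write $\mathsf B=\mathcal O(\theta)$ if
\[
\sum_{\tilde K}\langle\tilde k\rangle^{n}\langle\tilde m/T\rangle\sup_{K-K'=\tilde K}|\p_t^i\mathsf B_{KK'}|\lesssim\theta
\]
for the finitely many $n$ and $i$ used below; always $i\le402$. These bounds are compatible with products and with conjugation by powers of $D$.

We have $\lambda=\mathcal O(1)$, and we claim $\mathsf H=\mathcal O(\eps)$. By \eqref{H1} and \eqref{tail}, with $N_0$ large, $p$ is $O(\eps)$ in $\ell^1$ with weight $\langle k\rangle^n\langle\mu\rangle^3\langle T^{-1/10}\mu\rangle^{1000}$. By \eqref{p}, each time derivative costs at most a factor $\langle k\rangle^2\langle T^{-1/10}\mu\rangle^2$. The multipliers in (A1) have bounded time derivatives, so the claim follows.

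\textbf{The energy.} For $g^\pm=(g_1\pm g_2)/\sqrt2$, the first two terms of \eqref{g} read
\begin{equation}\label{ham}
\dot g^+=i(\mathsf Ag^++\mathsf Bg^-),\qquad\dot g^-=-i(\mathsf B^*g^++\mathsf Cg^-).
\end{equation}
Here $\mathsf A$ and $\mathsf C$ are self-adjoint and equal to $\alpha D+D\,\mathcal O(\eps)$, and $\mathsf B=D\,\mathcal O(\eps)-i\lambda$. Define $\Gamma_0=0$ and
\[
\alpha\big(D(\Gamma_{n}-\Gamma_{n+1})+(\Gamma_{n}-\Gamma_{n+1})D\big)=\mathcal F(\Gamma_n),\qquad\mathcal F(\Gamma):=-i\dot\Gamma+\mathsf B^*+\mathsf C\Gamma+\Gamma\mathsf A+\Gamma\mathsf B\Gamma .
\]
Solving this equation divides matrix entries by $\alpha(k+k')\ge\alpha k_1$. By induction, $\Gamma_{n+1}-\Gamma_n=\mathcal O(k_1^{-n-1})$, with one time derivative lost in each step. For $\Gamma=\Gamma_{400}$ we get $\mathcal F(\Gamma)=D\,\mathcal O(T^{-4})$. Put $u=g^--\Gamma g^+$, $\mathsf N=1-\Gamma\Gamma^*$ and
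\[
E=\|g^+\|^2-\|g^-\|^2+2(\mathsf N^{-1}u,u)=:(\mathsf Sg,g).
\]
The time derivatives in $\Gamma$ are evaluated by \eqref{p}. So $E$ is a function of the state, and it is the same function at all times in $T\Z$.

System \eqref{ham} conserves $\|g^+\|^2-\|g^-\|^2$. With $\mathsf M=\mathsf C+\Gamma\mathsf B$, and up to terms containing $\mathcal F(\Gamma)$, it also gives
\[
\dot u=-i\mathsf Mu,\qquad\dot{\mathsf N}=-i\mathsf M\mathsf N+i\mathsf N\mathsf M^* .
\]
Hence the contribution of \eqref{ham} to $\dot E$ is $O(T^{-4}\|D^{1/2}g\|^2)$.

Let $\mathsf S_0$ be the Fourier multiplier that this construction gives for $\mathsf H=0$. Then $\mathsf S_0=1+\mathcal O(k_1^{-1})$ and $\mathsf S-\mathsf S_0=\mathcal O(\eps)$. In particular the commutator of $\Lambda$ and $\mathsf S$ has norm $\lesssim\eps T$. In the part of $\mathsf Q$ linear in $p^\flat$, the frequency of $p^\flat$ is $K-K'$. So (A2) yields
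\[
|(\mathsf Qg,g')|\lesssim\eps\|\Lambda g\|\|\Lambda g'\|+\eps T\big(\|\Lambda g\|\|g'\|+\|g\|\|\Lambda g'\|\big)+\eps^2T^2\|g\|\|g'\| .
\]
Since $\nu\eps^2T^2\approx T^{-2}$ and $\|g\|^2\lesssim E_*$, Young's inequality gives
\begin{equation}\label{E}
\dot E+\nu\|\Lambda g\|^2\lesssim T^{-2}E_* .
\end{equation}
This improves the bound on $g$ in \eqref{H1}.

\textbf{Return of (S2).} Suppose that $s_*=N$ and $E(NT)>E_*$. Then \eqref{E} implies
\begin{equation}\label{contra}
E\ge\tfrac12E_*\ \text{ on }[0,NT],\qquad\int_0^{NT}\|\Lambda g\|^2dt\lesssim T^2E_* .
\end{equation}
Let $L=T^{3/5}$ and $\mathsf L=k^{-1}L\arctan(m/L)$. Then $|k\mathsf L|\le2L$ and $\dot{\mathsf L}\le-1+m^2/L^2$. For $T/(4k_1)\le t\le T/(2k_1)$, every mode of $p^\flat$ has $|m|\ge T/(4k_1)$. On this interval, the part of $\mathsf H$ linear in $p^\flat$ couples only modes with $|m|+|m'|\ge T/(4k_1)$. Therefore
\[
|(D^{\frac12}\mathsf HD^{\frac12}g,\sigma_1\mathsf L\mathsf S_0g)|\lesssim L\eps k_1T^{-1}\|\Lambda g\|\|g\|+L\eps^2\|g\|^2 .
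\]
The linear inviscid terms conserve the form $\mathsf S_0$ mode by mode, up to $O(T^{-4}k)$. The viscous terms contribute $O(\nu L\|(\Lambda+T)g\|^2)$. Altogether,
\[
\tfrac d{dt}(\mathsf L\mathsf S_0g,g)\le-\tfrac12\|g\|^2+CL^{-2}\|\Lambda g\|^2+o(E_*).
\]
Integrating over the interval and using \eqref{contra} gives $T^{0.99}\lesssim T^{0.6}+T^{0.8}$, which is false for large $T$. Hence (S2) holds at time $NT$.

\subsection{Low Frequencies}
Let $\varpi(t)=\max\{|k|/|K|:1\le|k|\le k_*,\ j\in\Z\}$. Each $k$ has $O(k)$ critical times in $[0,NT]$, so
\[
\int_0^{NT}\varpi\,dt\lesssim k_*^2\ln T .
\]
For $|k|\le k_*$, every replacement of a multiplier leading to \eqref{hyd} has error $O(\varpi)$. Thus, between jumps, $(\rho,w)$ solves \eqref{hyd} up to errors. With the weight $e^{d(k)}$, the inviscid errors are $O(k_*\varpi\eps^2+k_*\eps^4)$ in $\cX$. By (A2) and \eqref{tame}, all viscous terms other than $\nu\p_Y^2$ are $O(\eps^2/T)$ in $L^2_s\cX^-$.

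Evaluate the cubic Taylor polynomial of $\mathcal N$ from \eqref{nf} at $\mathbf 1_{|k|\le k_*}(\rho,w)$. Write its $k$-th horizontal coefficient as $-i\eps e^{-i\alpha kt}\tilde f^k$. The linear part of $\mathcal N$ is $(\rho+w)_{\neq}$, and its part of degree $n$ contains at most $n-1$ horizontal derivatives. Hence
\[
\sum_{k\le k_*}e^{d(k)}\|\tilde f^k-f^k\|_{\mathcal Y}\lesssim k_*\eps .
\]
The truncation leaves an error $O(k_*^3\eps^4)$ in \eqref{nf}. Since $\rho_=$ and $w_=$ are $O(\eps^2)$,
\[
\alpha T(\mathcal C-1)=c+O(\eps^2),\qquad c:=\zeta+\sum_{k\le k_*}\big(|f^k(z)|^2-|f^k(-z)|^2\big).
\]
We conclude that $\tilde f^k$ solves \eqref{wave} with $\beta_T$ in place of $\beta$, with this real $c$, and with a remainder $\mathcal R^k$. The remainder includes a defect $O(k_*\eps)$ at each of the $O(k_*^2)$ jump times. Counting these defects in the $L^1_s$ norm,
\begin{equation}\label{R}
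\sum_{k\le k_*}e^{d(k)}\|\mathcal R^k\|_{L^1_s\cX+L^2_s\cX^-}\lesssim k_*^3\eps\ln T\le T^{-0.45}.
\end{equation}

\textbf{The modes $k\ge2$.} The $\ell^2$ energy estimate and $\sup_k\|S_k\|^k<\infty$ give $e^{d(k)}\|\tilde f^k\|_{\ell^2}\lesssim T^{-1/3}$. In the $\cX$ energy estimate, the potential and the moving weight contribute $Ck_*\|\tilde f^k\|_\cX^2$. For $|\mu|\ge Ck_*$ this is absorbed by the dissipation. For $|\mu|\le Ck_*$ the weight is $\lesssim k_*^4$. Apart from the remainder,
\[
\tfrac d{ds}\|\tilde f^k\|_\cX^2+2k_*^2\|\tilde f^k\|_\cX^2+\|\tilde f^k\|_{\cX^+}^2\lesssim k_*^{10}\|\tilde f^k\|^2_{\ell^2}.
\]
A jump changes only the mode $\mu=0$, which has weight one. Hence
\begin{equation}\label{fk}
e^{d(k)}\|f^k\|_{\mathcal Y}\lesssim T^{-\frac14},\qquad e^{d(k)}\|f^k(s)\|_\cX\lesssim e^{-k_*^2s}T^{-\frac14}+k_*^5T^{-\frac13}.
\end{equation}
The sum over $2\le k\le k_*$ is $o(1)$. If $s_*=N$, the second bound in (S3) holds at $s=N$.

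\textbf{The modes $k=0,1$.} The averages in \eqref{p} are driven only by the viscous terms. By (A2), \eqref{tame} and \eqref{H2}, and up to terms with integral $o(1)$,
\begin{align*}
\tfrac d{ds}\|\tilde f^1\|_\cX^2+\|\tilde f^1\|_{\cX^+}^2&\le C_0\big(\|\tilde f^1\|_\cX^2+\|\zeta\|_\cX^2\big),\\
\tfrac d{ds}\|\zeta\|_\cX^2+\|\zeta\|_{\cX^+}^2&\le C_0\|\tilde f^1\|_{\cX^+}^2 .
\end{align*}
Each jump at an integer time adds at most $C_0$, and $C_0$ is independent of $M$ and $M'$. Add the second inequality to $2C_0$ times the first, and interpolate $\cX$ between $\cX^+$ and the bound \eqref{H2}. This gives exponential damping at any prescribed rate, up to a constant source. So, with $C_1$ independent of $M$ and $M'$,
\[
\|f^1\|_{\mathcal Y}+\|\zeta\|_{\mathcal Y}\le C_1(M+1),\qquad\|f^1(s)\|_\cX+\|\zeta(s)\|_\cX\le\tfrac12M+C_1\quad(s\ge1).
\]
We take $M=2C_1+1$ and then $M'$ large. This improves \eqref{H1}, also across a jump at $s_*$. It gives (S4) at $s=N$.

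\subsection{Passage to the Limit}
Suppose that Theorem \ref{thm:main} fails along a sequence $\nu\to0$, with $n$ fixed. Let $s_*\le n+1$ be maximal such that the bootstrap hypotheses hold on $[0,s_*)$.

The functions $\tilde f^1$ and $\zeta$ are bounded in $H^4_z$. By their equations and \eqref{R}, they are asymptotically equicontinuous between integer times. Along a subsequence, $s_*$ and $\xi_{-1}$ converge, and $(f^1,\zeta)$ converges in $H^3_z$ uniformly in time. By \eqref{R} and \eqref{fk}, the limit $(f,\zeta)$ solves \eqref{wave} for $k=1$ with $c=\zeta+I-\check I$.

For the averages, \eqref{hyd} gives
\[
\p_s\zeta=\beta_T\zeta_{zz}+\beta_T\,\alpha T\big((\rho^2)_{zz}-2\rho w_{zz}\big)_=+o(1)\quad\text{in }L^1_sL^2_z,
\]
because $\int\varpi\,ds\to0$ and cubic terms have an extra factor $\eps$. Now $\rho-w$ is the reflection of $\rho+w$ through the origin. The cross terms between these two functions oscillate like $e^{\pm2i\alpha Ts}$ and tend weakly to zero. With $Q=2\re(\bar ff_{zz})$ and $\check Q(z)=Q(-z)$, the other terms give
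\[
\p_s\zeta=\beta\big((\zeta+I+\check I)_{zz}-Q+\check Q\big).
\]
Since $\p_sI=\beta Q$ between jumps, this is \eqref{zonal}. So $(f,\zeta)$ solves the limit system. Its amplitudes satisfy $|\xi_j|\in\cI_j$ at all integer times $j\le n$ that are reached.

Lemma \ref{lem:period} now improves \eqref{H2} for small $\nu$, so $s_*=n+1$. For $\alpha_0$ small, \eqref{limrec} gives \eqref{rec}.

Suppose finally that $|\xi_j|\in\cI_j$ for all $j\le N$. The factor $\frac12$ in Lemma \ref{lem:period}(ii) gives (S5) at $s=N$. The propagators of \eqref{wave} over $[0,N]$, with $\beta_T$ and the actual $c$, have norm at most $\frac12$. For $k\ge k_0$ this holds for every real $c$. For $2\le k<k_0$ it follows from Lemma \ref{lem:harm}, the choice of $j_0$, and the convergence of $c$. With \eqref{R} we obtain the first bound in (S3). The other conditions were recovered above, so $\cP^NU\in\cS$.

By Lemma \ref{lem:period}(i) and \eqref{rn}, the last amplified coefficient of $f^1$ is bounded below independently of $\nu$. In the second half of each period its vertical frequency is at least $T/2$. Moreover $\|U\|_{L^2}\approx\|p\|_{L^2}$ and $\|\nabla U\|_{L^2}\approx\|\Lambda p\|_{L^2}\lesssim\eps T$. Since $\eps\approx\nu^{1/6}$, this gives \eqref{size} and \eqref{diss}. All conclusions thus hold along the subsequence, which is a contradiction. \qed

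\section{The Horseshoe}\label{sec:horse}
We deduce Theorem \ref{thm:chaos} from Theorem \ref{thm:main}. Call a path in $\cS$ \emph{crossing} if $|\xi_0|$ runs from one endpoint of $\cI_0$ to the other. Crossing paths exist for both signs of $\xi_0$. Indeed, take $f^1_0=a_*\xi_0$ and $f^1_{-1}=\delta^{1/3}e^{-i\varphi}a_*r_{N-1}$, and let $\zeta$ and all other coefficients vanish. Then $h$ and $W$ are trigonometric polynomials with frequencies $O(T)$, and the corresponding data satisfy (S1)--(S5).

Along a crossing path, $\xi_{-1}$ has a fixed sign by \eqref{B}. By \eqref{rec}, $\xi_1$ has opposite signs at the two ends, where $|\xi_1|\gtrsim\Theta r_{N-1}\gg1$. So, for either choice of sign, there is a subpath on which $\xi_1$ stays in $\pm\cI_1$ and joins its endpoints.

Suppose that $1\le n<N$, and that on some subpath $|\xi_j|\in\cI_j$ for $j\le n$ while $|\xi_n|$ joins the endpoints of $\cI_n$. By \eqref{rec} and \eqref{rn},
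\[
\Big|\ln\frac{|\xi_{n+1}|}{r_{n+1}}-2\ln\frac{|\xi_n|}{r_n}-\ln\frac{|\xi_{n-1}|}{r_{n-1}}\Big|\le3N^{-3},\qquad\sgn\xi_{n+1}=-\sgn\xi_{n-1}.
\]
Since $2\theta_n-\theta_{n-1}-\theta_{n+1}=2N^{-2}$, the values of $|\xi_{n+1}|$ at the two ends lie on opposite sides of $\cI_{n+1}$. We pass to a further subpath and continue. After $N$ steps we have a subpath whose image under $\cP^N$ is again crossing. As $N$ is odd, the sign of $\xi_N$ is determined by that of $\xi_1$, which we chose freely.

Let $\cS'\subset\cS$ be the compact set on which $|\xi_j|\in\cI_j$ for all $j\le N$. Define
\[
\Sigma^+=\bigcap_{i\ge0}\cP^{-iN}\cS',\qquad\pi(U)=\big(\sgn\xi(\cP^{iN}U)\big)_{i\ge0}.
\]
The map $\pi$ is continuous on $\Sigma^+$ and intertwines $\cP^N$ with the shift. For any sequence of signs, the construction gives nested compact subpaths. A point in their intersection lies in $\Sigma^+$ and realizes the sequence. Thus $\pi$ is onto.

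Finally let $\Sigma=\bigcap_{i\ge0}\cP^{iN}\Sigma^+$. This is a decreasing intersection of compact sets, each of which is mapped onto $\{-1,1\}^{\mathbb N_0}$. Hence $\cP^N\Sigma=\Sigma$ and $\pi$ is onto on $\Sigma$. The elements of $\Sigma$ are smooth by parabolic regularity, and the entropy of $\cP^N$ on $\Sigma$ is at least $\ln2$. The bounds \eqref{size} and \eqref{diss} hold on each block of length $NT$ by Theorem \ref{thm:main}. \qed

\appendix
\section{Estimates for the Linear Dynamics}
\begin{proof}[Proof of Lemma \ref{lem:lin}]
Let $k\ge1$ and $\vartheta=\alpha k$. System \eqref{lin} is equivalent to $p_2=(\dot p_1-\lambda p_1)/(i\vartheta)$ and, for $q=-ip_1$,
\begin{equation}\label{schr}
\ddot q+\big(\vartheta^2-\langle\tau\rangle^{-4}\big)q=0 .
\end{equation}
The Volterra equations at $\pm\infty$ and the bound $|\lambda|\le\langle\tau\rangle^{-1}$ give the estimate for $\Omega^{\pm1}$, uniformly in $\vartheta\ge\alpha$. For $\vartheta\ge2$, the logarithmic derivative of $|\dot q|^2+(\vartheta^2-\langle\tau\rangle^{-4})|q|^2$ has integral $O(\vartheta^{-2})$. So $\|S_k\|\le1+C\vartheta^{-2}$ in this range.

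Now let $\vartheta\le2$. Let $u_1$ and $u_2$ solve \eqref{schr} and be asymptotic at $+\infty$ to $\cos\vartheta\tau$ and $\vartheta^{-1}\sin\vartheta\tau$. Their Wronskian is $1$. The potential has a finite second moment, so their data at $\tau=0$ are continuous in $\vartheta\in[0,2]$. For $\vartheta=0$ we have $u_1=\langle\tau\rangle(\frac\pi2-\arctan\tau)$, and thus $u_1(0)\dot u_1(0)=-\frac\pi2$.

Let $A_\mp+iB_\mp$ be the coefficient of $\rho+w$ just before and just after the jump. By the definition of $(\rho,w)$, the real function $q$ is asymptotic to $\pm(A_\pm\cos\vartheta\tau+B_\pm\sin\vartheta\tau)$ at $\pm\infty$. Hence
\[
q(\tau)=A_+u_1(\tau)+\vartheta B_+u_2(\tau)=-A_-u_1(-\tau)+\vartheta B_-u_2(-\tau).
\]
Taking Wronskians at $\tau=0$ yields
\[
A_+=O(|A_-|+|B_-|),\qquad B_+=2\vartheta^{-1}u_1(0)\dot u_1(0)A_-+O(|A_-|+|B_-|).
\]
Thus $\|S_k\|\le C/\vartheta$. For $k=1$, put $G=-2\alpha^{-1}u_1(0)\dot u_1(0)=(\pi+o(1))/\alpha$. With $Z=i(A_-+iB_-)$ we obtain $S_1Z=G\im Z+O(|Z|)$.
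\end{proof}

\begin{thebibliography}{MGCH14}
\bibitem[BGIY26]{BGIY} D. Bian, E. Grenier, G. Iooss, Z. Yang, On the turbulence threshold for plane Couette flow and pipe Poiseuille flow, arXiv:2612.46018.
\bibitem[BM15]{BM} J. Bedrossian, N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, Publ. Math. IH\'ES 122 (2015).
\bibitem[Br04]{Br} Y. Brenier, Hydrodynamic structure of the augmented Born--Infeld equations, Arch. Ration. Mech. Anal. 172 (2004).
\bibitem[DM23]{DM} Y. Deng, N. Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces, Comm. Pure Appl. Math. 76 (2023).
\bibitem[Do24]{D} M. Dolce, Stability threshold of the 2D Couette flow in a homogeneous magnetic field using symmetric variables, Comm. Math. Phys. 405 (2024).
\bibitem[Kn25]{K} N. Knobel, Suppression of fluid echoes and Sobolev stability threshold for 2D dissipative fluid equations around Couette flow, arXiv:2505.23391.
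\bibitem[KY01]{KY} J. Kennedy, J. A. Yorke, Topological horseshoes, Trans. Amer. Math. Soc. 353 (2001).
\bibitem[KZ23]{KZ} N. Knobel, C. Zillinger, On echoes in magnetohydrodynamics with magnetic dissipation, J. Differential Equations 367 (2023).
\bibitem[LXY19]{LXY} C.-J. Liu, F. Xie, T. Yang, MHD boundary layers theory in Sobolev spaces without monotonicity I: Well-posedness theory, Comm. Pure Appl. Math. 72 (2019).
\bibitem[MGCH14]{MGCH} G. Mamatsashvili, D. Gogichaishvili, G. Chagelishvili, W. Horton, Nonlinear transverse cascade and two-dimensional magnetohydrodynamic subcritical turbulence in plane shear flows, Phys. Rev. E 89 (2014), arXiv:1409.8543.
\bibitem[MZ22]{MZ} N. Masmoudi, W. Zhao, Stability threshold of two-dimensional Couette flow in Sobolev spaces, Ann. Inst. H. Poincar\'e C 39 (2022).
\bibitem[Ne93]{Ne} G. Nenciu, Linear adiabatic theory. Exponential estimates, Comm. Math. Phys. 152 (1993).
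\bibitem[NSC26]{NSC} The Navier--Stokes equations are chaotic, arXiv:2612.09214.
\bibitem[SYE06]{SYE} J. Skufca, J. A. Yorke, B. Eckhardt, Edge of chaos in a parallel shear flow, Phys. Rev. Lett. 96 (2006).
\bibitem[TTRD93]{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy, T. A. Driscoll, Hydrodynamic stability without eigenvalues, Science 261 (1993).
\bibitem[WYZ26]{WYZ} J. Wu, T. Yu, N. Zhu, Stability threshold of Couette flow for two-dimensional MHD equations on the infinite channel, arXiv:2611.20571.
\bibitem[WZ23]{WZ} D. Wei, Z. Zhang, Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow, Tunis. J. Math. 5 (2023).
\end{thebibliography}
\end{document}
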